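# The fractal Weyl law for open quantum cat maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** An open quantum cat map is the product of a quantized toral automorphism and a quantized cutoff. The fractal Weyl law predicts that it has about $N^\delta$ eigenvalues outside a small disk, where $N$ is the inverse Planck constant and $2\delta$ is the dimension of the trapped set. Upper bounds of this order are known in great generality, but matching lower bounds have been confined to Walsh models. We prove the law, for all large $N$, for an open class of smooth cutoffs of cat maps with large trace. For a dense set of dimensions and suitable $N$, we also count the eigenvalues exactly and show that they form a thin band. As a consequence, the exponent $\delta$ is attained for almost every cutoff with the same trapped set.

## 1. Introduction

In [DJe], Dyatlov and Jézéquel studied quantum cat maps $M_{N,\theta}$ and their damped versions
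$$T_b:=\mathrm{Op}_{N,\theta}(b)M_{N,\theta}.$$
Under a control assumption, they showed that the spectrum of $T_b$ stays in a disk of radius less than 1 as $N\to\infty$. When $b$ vanishes on an open set, $T_b$ is an *open quantum map*. This is a standard model of chaotic scattering, in which eigenvalues play the role of resonances.

The next question is how many eigenvalues stay away from zero. Let $\mathcal N_b(r)$ be the number of eigenvalues of $T_b$ in $\{|z|\ge r\}$, with algebraic multiplicity. Let $2\delta$ be the dimension of the *trapped set*
$$K_b:=\{\rho\in\mathbb T^2:\ A^k\rho\in\operatorname{supp}b\text{ for all }k\in\mathbb Z\},$$
where $A$ is the classical map. The *fractal Weyl law* is the prediction that, for small $r>0$,
$$C^{-1}N^\delta\le \mathcal N_b(r)\le CN^\delta. \tag{1.1}$$

Upper bounds of this type go back to Sjöstrand [Sj]. To our knowledge, the lower bound has not been proved for any semiclassical system with $0<\delta<1$; see §1.3. This paper proves it for a class of open cat maps.

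### 1.1. Setting and lower bounds on the number of eigenvalues

We use the quantization of [DJe, §2.2] on $\mathbb T^2$, with coordinates $(q,p)$. The operators $\mathrm{Op}_{N,\theta}(b)$ and $M_{N,\theta}$ act on an $N$-dimensional space $\mathcal H_N(\theta)$. For each $N$ we fix any $\theta$ satisfying the quantization condition of [DJe].

For an integer $t\ge3$, let
$$A=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad \Lambda+\Lambda^{-1}=t,\quad \Lambda>1 .$$
In the coordinates
$$X:=\Lambda q-p,\qquad \Xi:=\Lambda p-q,$$
the map $A$ is $(X,\Xi)\mapsto(\Lambda X,\Xi/\Lambda)$.

Fix an integer $n\ge2$, the number of branches, and assume $\Lambda\ge10n$. Put
$$\mathcal A:=\{0,\dots,n-1\},\qquad Q:=(-\tfrac12,n-\tfrac12)\times(-2n,2n).$$
A *profile* $\beta\in C_c^\infty(Q)$ defines a function $b_0:=\beta(X,\Xi)$ on $\mathbb R^2$. Our cutoff $b$ is the $\mathbb Z^2$-periodization of $b_0$. Let
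$$\mathcal C:=\Big\{\sum_{i\ge0}j_i\Lambda^{-i}:\ j_i\in\mathcal A\Big\},\qquad \delta:=\frac{\log n}{\log\Lambda}.$$
In each theorem below, the trapped set is $\mathcal C\times\mathcal C$ in the coordinates $(X,\Xi)$; see §2.1. It has dimension $2\delta$.

**Theorem 1.** *Let $\beta\in C_c^\infty(Q)$ be nonzero at every point of $\mathcal A\times\mathcal A$. Then for each sufficiently large $t$ there exists $r_0>0$ with the following property. For every $r\in(0,r_0]$ there exists $C$ such that (1.1) holds for all large $N$.*

The lower threshold on $t$ is locally uniform in $\beta$. Thus, for a fixed large $t$, the law holds for an open set of profiles. No arithmetic condition is imposed on $N$.

### 1.2. Further results

In Theorem 1 the dimension is small, since $t$ is large compared with $n$. The next result covers a dense set of $\delta\in(0,1)$.

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to 1 near $[0,1]$. Let $\chi_n\in C_c^\infty((-\frac12,n-\frac12);[0,1])$ equal 1 on $[-\frac14,n-\frac34]$. Denote by $b_*$ the cutoff with profile $\chi_n(X)\chi(\Xi/n)$.

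**Theorem 2.** *There is a constant $C$, independent of $n$ and $t$, such that the following holds whenever $t\ge Cn$. If $k$ is large and*
$$\Big|\frac{nN}{(\Lambda^2-1)\Lambda^{k-1}}-1\Big|\le\frac1\Lambda, \tag{1.2}$$
*then $T_{b_*}$ has exactly $n^k$ eigenvalues in the annulus*
$$\Big|\,|z|\sqrt{\Lambda/n}-1\Big|\le Cn/\Lambda .$$
*All its other eigenvalues satisfy $|z|\le C(n/\Lambda)^{3/2}$.*

Here $n^k\asymp N^\delta$, and the integers satisfying (1.2) for some $k$ have positive logarithmic density. The radius $\sqrt{n/\Lambda}=\Lambda^{(\delta-1)/2}$ corresponds to half the classical escape rate. This is where resonances have been predicted to concentrate [LSZ, JN].

The special form of $b_*$ can be removed at the cost of a null set and a subsequence of $N$.

**Theorem 3.** *Let $t\ge Cn$ as in Theorem 2, and let $b$ have an arbitrary profile in $C_c^\infty(Q)$. For almost every $\zeta\in\mathbb R$ and all sufficiently small $r>0$,*
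$$0<\limsup_{N\to\infty}N^{-\delta}\,\mathcal N_{b_*+\zeta b}(r)<\infty .$$

Eigenvalues multiply under tensor products. Hence Theorem 1 also gives the law on tori of every even dimension, for direct sums of these matrices and products of these cutoffs.

We do not prove the fractal Weyl law for arbitrary holes or for nonlinear dynamics. The proof uses that the expansion rate is constant, so that all trapped trajectories have the same Ehrenfest time.

### 1.3. Overview of history

After [Sj], fractal upper bounds were proved by Guillopé–Lin–Zworski [GLZ] for Schottky groups, by Sjöstrand–Zworski [SZ] for semiclassical operators, and by Nonnenmacher–Sjöstrand–Zworski [NSZ] for open quantum maps. Dyatlov–Jin [DJi] treated open baker's maps. The conjecture that these bounds are sharp is supported by numerical work, including Lu–Sridhar–Zworski [LSZ] and Schomerus–Tworzydło [ST]. See the survey [No].

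The closest earlier result is due to Nonnenmacher–Zworski [NZ]. They obtained the exact law for a baker's map in which the Fourier transform is replaced by the Walsh transform. That model is explicitly solvable, but it is not a semiclassical quantization of the classical map. For hyperbolic surfaces, the lower bounds in strips obtained from trace formulas [GZ] are far below the predicted order.

Work on the closed map subsequent to [DJe], such as [Ki, KORS], concerns the distribution of eigenfunctions and does not address (1.1).

Several ingredients below are borrowed. Weights measuring the distance to the trapped set are the escape functions of [Sj, NSZ]. The condition (1.2) makes a finite Fourier matrix nearly unitary, in the spirit of the special alphabets of [DJi]. Passing from one example to almost all by subharmonicity follows Christiansen–Hislop [CH].

### 1.4. Outline of the proof

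Up to negligible errors, the nonzero spectrum of $T_b$ is that of a sum of $n$ dilations with oscillating weights, followed by a cutoff. We sample functions at $n^k\asymp N^\delta$ nodes which resolve $\mathcal C$ down to the Planck scale. In a suitable norm, the operator is then close to one of rank $\mathcal O(n^k)$.

This gives only an upper bound, because the finite rank part could be nilpotent. The main point is to show that it is invertible, with least singular value much larger than the error.

The nodes form clusters of size $n$. On one cluster, the image of a function is close to an exponential polynomial, whose coefficients are the jets of the function at $n$ other nodes. Thus the finite rank part is, up to a permutation, block diagonal. Each block solves a Hermite interpolation problem for exponential polynomials.

Under (1.2), values alone suffice and the block is close to a discrete Fourier transform. For general $N$ that block may be singular, so we also keep derivatives. We then prove invertibility using the Harish-Chandra–Itzykson–Zuber formula and a central limit theorem.

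### 1.5. Structure of the paper

- In §2 we pass from the torus to an operator on the line.
- In §3 we prove Theorems 1–3, assuming the key estimate, Proposition 3.3.
- In §4 we prove that estimate.
- Appendix A treats the interpolation matrices.

**Notation.** We write $\langle s\rangle=(1+s^2)^{1/2}$. The symbol $o(1)$ refers to $N\to\infty$ with $n,t,\beta$ fixed.

## 2. Preliminaries

### 2.1. The classical dynamics

**Lemma 2.1.** *Suppose $w\in\mathbb Z^2$ and both $\rho$ and $A\rho-w$ have coordinates $(X,\Xi)$ in $Q$. Then $w=(j,0)$ with $j\in\mathcal A$.*

*Proof.* The vector $w=(j,l)$ has coordinates $X_w=\Lambda j-l$ and $\Xi_w=\Lambda l-j$. The hypothesis gives $|X_w|\le(\Lambda+1)n$ and $|\Xi_w|\le4n$. Since $(\Lambda^2-1)l=\Lambda\Xi_w+X_w$ and $\Lambda\ge10n$, we get $l=0$. Then $j=X(\rho)-X(A\rho-w)/\Lambda$ lies in $(-1,n)$. ∎

The branch $j$ acts by
$$(X,\Xi)\mapsto(\Lambda(X-j),\ \Xi/\Lambda+j). \tag{2.1}$$
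Iterating in both directions shows that $K_b\subset\mathcal C\times\mathcal C$, with equality if $\mathcal C\times\mathcal C\subset\operatorname{supp}\beta$.

Every point of $\mathcal C$ is within $(n-1)/(\Lambda-1)$ of $\mathcal A$. So equality holds in Theorems 1 and 2. In Theorem 3 it holds for all but countably many $\zeta$.

### 2.2. Quantization and the model operator

Put $h=(2\pi N)^{-1}$. We recall the following from [DJe, §2].

The space $\mathcal H_N(\theta)\subset\mathscr S'(\mathbb R)$ is a joint eigenspace of the quantum translations $U_w$, $w\in\mathbb Z^2$, with unimodular eigenvalues $e_w$. Denote its inclusion into $\mathscr S'$ by $\iota$. The map $\Pi=\sum_w\overline{e_w}U_w$ sends $\mathscr S(\mathbb R)$ to $\mathcal H_N(\theta)$. The operator $M_{N,\theta}$ is the restriction of a metaplectic operator $M$ satisfying $MU_w=U_{Aw}M$.

Let $B=\mathrm{Op}_h(b_0)$ be the Weyl quantization on the line. Since $\mathrm{Op}_h(b)=\sum_wU_wBU_w^{-1}$, we have
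$$T_b=\Pi BM\iota . \tag{2.2}$$

Define
$$L:=\frac{2\pi nN}{\Lambda^2-1},\qquad y:=LX,\qquad \eta:=\Xi/n .$$
Then $dy\wedge d\eta=h^{-1}dq\wedge dp$. After conjugating by a metaplectic operator and a dilation, we may use $y$ as the position variable, with Planck constant 1.

In this representation, $B$ has integral kernel
$$\kappa\Big(\frac{y+y'}{2L},\,y-y'\Big),\qquad \kappa(X,s):=\frac1{2\pi}\int\beta(X,n\eta)e^{is\eta}\,d\eta . \tag{2.3}$$
By (2.1), the operator $U_{-(j,0)}M$ is a unimodular multiple of
$$f(y)\mapsto\Lambda^{-1/2}e^{ijy/n}f(y/\Lambda+jL).$$
We are thus led to the operator
$$Gf(y):=\sum_{j\in\mathcal A}\omega_je^{ijy/n}f(y/\Lambda+jL),\qquad|\omega_j|=1 .$$
The phases $\omega_j$ are determined in the proof of Proposition 2.3. Their values play no role.

### 2.3. Unfolding the torus

Call an $N$-dependent Hilbert space $\mathcal H$, with $\mathscr S\subset\mathcal H\subset\mathscr S'$, *admissible* if both inclusions are bounded by a fixed power of $N$ in terms of a fixed Schwartz seminorm. The weighted spaces used below are admissible. The maps $\iota$ and $\Pi$ obey bounds of the same kind.

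**Lemma 2.2.** *Let $S_1:\mathcal H_1\to\mathcal H_2$ and $S_2:\mathcal H_2\to\mathcal H_1$ be compact, with norms $\mathcal O(N^C)$. Let $E$ be compact on $\mathcal H_2$, with norm $\mathcal O(N^{-\infty})$. Then $S_1S_2+E$ has the same nonzero eigenvalues, with multiplicities, as a compact operator*
$$(S_2S_1\oplus0)+\mathcal O(N^{-\infty})\quad\text{on }\mathcal H_1\oplus\mathcal H_2 .$$

*Proof.* We may assume $E\ne0$. With $\epsilon=\|E\|^{1/2}$, write
$$S_1S_2+E=\begin{pmatrix}S_1&\epsilon\end{pmatrix}\begin{pmatrix}S_2\\ E/\epsilon\end{pmatrix}$$
and exchange the two factors. ∎

**Proposition 2.3.** *Let $\mathcal H$ be admissible. The nonzero eigenvalues of $\Lambda^{1/2}T_b$, with multiplicities, are those of a compact operator*
$$(BG\oplus0)+\mathcal O(N^{-\infty})$$
*on $\mathcal H\oplus\mathcal H'$, for some Hilbert space $\mathcal H'$.*

*Proof.* Let $B'$ quantize a profile in $C_c^\infty(Q)$ equal to 1 near $\operatorname{supp}\beta$. The kernels of $B$, $B'$ and $BG$ have polynomially bounded Schwartz seminorms. The kernel of $B'B-B$ has all these seminorms $\mathcal O(N^{-\infty})$, by the composition formula [Zw, Chapter 4].

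By (2.2),
$$T_b=(\Pi B')(BM\iota)+\mathcal O(N^{-\infty}).$$
Lemma 2.2 replaces this with
$$BM\iota\Pi B'=\sum_{w\in\mathbb Z^2}c_w\,BU_{-w}MB',\qquad|c_w|=1 .$$

If $w\notin\mathcal A\times\{0\}$, Lemma 2.1 shows that the support of the symbol of $B'$, moved by $\rho\mapsto A\rho-w$, is at distance at least $c\langle w\rangle$ from $\operatorname{supp}b_0$. The corresponding term is therefore $\mathcal O(N^{-\infty}\langle w\rangle^{-\infty})$ in all Schwartz seminorms of its kernel.

The remaining terms sum to $\Lambda^{-1/2}BGB'$. A second application of Lemma 2.2 replaces $(BG)B'$ with $B'BG=BG+\mathcal O(N^{-\infty})$. ∎

### 2.4. Nodes

Fix $k\ge2$. For a word $v=v_0\dots v_{i-1}$ in the alphabet $\mathcal A$, put
$$y_v:=L\sum_{l<i}v_l\Lambda^{-l}.$$
The points $y_v$ with $v\in\mathcal A^k$ are the *nodes*. Let
$$a:=L\Lambda^{1-k}.$$
Distinct nodes are at distance at least $a$. For $u\in\mathcal A^{k-1}$ and $j,j'\in\mathcal A$,
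$$y_{uj'}=y_u+aj',\qquad y_u/\Lambda+jL=y_{ju}. \tag{2.4}$$
We always choose $k$ so that $a$ lies in a compact subset of $(0,\infty)$ independent of $N$. Then $n^k\asymp N^\delta$.

## 3. Proofs of Theorems 1–3

### 3.1. The upper bound

The following is a case of the known bound [NSZ]. We include a proof for our operators.

**Proposition 3.1.** *For every profile and every $r>0$, we have $\mathcal N_b(r)=\mathcal O(N^\delta)$.*

*Proof.* 1. Choose $k$ with $a\in[1,\Lambda)$. Let $d(y)$ be the distance from $y$ to the nodes. For $\tau,R\ge1$, put
$$W:=(1+d/R)^{-\tau},\qquad \mathcal H:=L^2(W^2dy).$$
By Schur's test,
$$\|B\|_{\mathcal H\to\mathcal H}\le\int\sup_X|\kappa(X,s)|\,(1+|s|/R)^\tau ds .$$
Once $R$ is large depending on $\tau$, this is at most a constant $C_\beta$ independent of $\tau$.

2. By (2.4), $d(y/\Lambda+jL)\le(d(y)+na)/\Lambda$. Hence $G$ is bounded uniformly in $N$. With $R':=\Lambda R+na$, we also get
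$$\Lambda^{-1/2}\|1_{d\ge R'}G\|_{\mathcal H\to\mathcal H}\le n(2/\Lambda)^\tau .$$
Fix $\tau$, and then $R$, so that $\|\Lambda^{-1/2}B1_{d\ge R'}G\|\le r/4$.

The set $\{d<R'\}$ has measure $\mathcal O(n^k)$. So (2.3) shows that $F:=\Lambda^{-1/2}B1_{d<R'}G$ satisfies $\|F\|_{\mathrm{HS}}^2=\mathcal O(n^k)$.

3. By Proposition 2.3, the nonzero eigenvalues of $T_b$ are those of an operator within $r/2$ of $F\oplus0$. Weyl's inequality between eigenvalues and singular values gives
$$r\sqrt{\mathcal N_b(r)}\le\frac r2\sqrt{\mathcal N_b(r)}+\|F\|_{\mathrm{HS}},$$
which finishes the proof. ∎

### 3.2. Splitting the spectrum and the key estimate

Let $\mathcal U$ be a compact operator on a Hilbert space $\mathcal H$. We say that $\mathcal U$ is *split of rank $D$, with constants $(C_0,\sigma,\varepsilon)$*, if there exist maps
$$R:\mathcal H\to\mathbb C^D,\qquad J:\mathbb C^D\to\mathcal H$$
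and invertible $D\times D$ matrices $V,\Delta$ such that
$$RJ=I,\qquad\|R\|,\|J\|,\|V\|,\|V^{-1}\|\le C_0,\qquad\|\Delta^{-1}\|\le\sigma^{-1},$$
and, for all $f\in\mathcal H$,
$$\|R\,\mathcal Uf-V\Delta Rf\|\le\varepsilon\|f\|, \tag{3.1}$$
$$\|\mathcal Uf\|\le C_0^2\|\Delta Rf\|+\varepsilon\|f\| . \tag{3.2}$$
Note that $C_0\ge1$.

**Lemma 3.2.** *If $6C_0^4\varepsilon<\sigma$, then $\mathcal U$ has exactly $D$ eigenvalues in $\{|z|>\sigma/(2C_0)\}$. All its other eigenvalues satisfy $|z|\le3C_0^3\varepsilon$.*

*Proof.* Suppose $\mathcal Uf=zf$, with $f\ne0$ and $|z|\le\sigma/(2C_0)$. By (3.1),
$$C_0^{-1}\|\Delta Rf\|\le|z|\,\|Rf\|+\varepsilon\|f\|\le(2C_0)^{-1}\|\Delta Rf\|+\varepsilon\|f\| .$$
Thus $\|\Delta Rf\|\le2C_0\varepsilon\|f\|$, and (3.2) gives $|z|\le3C_0^3\varepsilon$.

Each operator $(1-s)\mathcal U+sJV\Delta R$, $0\le s\le1$, also satisfies (3.1) and (3.2). None of them has an eigenvalue on the circle $|z|=\sigma/(2C_0)$, so the number of eigenvalues outside it does not depend on $s$. At $s=1$, the nonzero eigenvalues are the $D$ eigenvalues of $V\Delta$. They have modulus at least $\sigma/C_0$. ∎

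For $m\ge1$, let $\mathcal H^{k,m}$ be the admissible space with norm
$$\|f\|^2:=\sum_{v\in\mathcal A^k}|f|_v^2,\qquad
|f|_v^2:=\sum_{\ell\le m+1}\int|f^{(\ell)}(y)|^2\langle y-y_v\rangle^{-2m-2}dy .$$

**Proposition 3.3.**

1. *Let $\beta$ be as in Theorem 1 and let $t$ be large. For every large $N$ one can choose $k,m$, with $n^k\asymp N^\delta$, so that $BG$ is split of rank $mn^k$ on $\mathcal H^{k,m}$. The numbers $m$, $C_0$, $\sigma^{-1}$ are bounded independently of $N$, and $\varepsilon=\sigma/(20C_0^4)$.*

2. *In the setting of Theorem 2, $BG$ is split of rank $n^k$ on $\mathcal H^{k,1}$, with*
$$\Delta=\sqrt n\,I,\qquad\sigma=\sqrt n,\qquad\varepsilon=C\sqrt n\cdot n/\Lambda .$$
*The matrix $V$ is within $Cn/\Lambda$ of a unitary matrix. Here $C$ and $C_0$ are independent of $n,t,N$.*

Extend $R$ by zero on $\mathcal H'$. For large $N$, the operator in Proposition 2.3 is then split with the same data and with $\varepsilon$ doubled.

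### 3.3. Proofs of the theorems

*Proof of Theorem 1.* By part 1 of Proposition 3.3 and Lemma 3.2, $T_b$ has $mn^k\ge cN^\delta$ eigenvalues of modulus greater than $\Lambda^{-1/2}\sigma/(2C_0)$. This radius is bounded below independently of $N$. The upper bound is Proposition 3.1. ∎

*Proof of Theorem 2.* If $n/\Lambda$ is small enough, part 2 of Proposition 3.3 and Lemma 3.2 apply. They show that $\Lambda^{1/2}T_{b_*}$ has exactly $n^k$ eigenvalues of modulus greater than $\sqrt n/(2C_0)$. The others have modulus at most $C\sqrt n\cdot n/\Lambda$.

Let $z$ be one of the large eigenvalues, with eigenvector $f$ of the split operator. Then (3.2) gives $\|f\|\le C\|Rf\|$, and (3.1) gives
$$\|zRf-\sqrt n\,VRf\|\le C\varepsilon\|Rf\| .$$
Since $V$ is nearly unitary, $\big||z|-\sqrt n\big|\le C\sqrt n\cdot n/\Lambda$. Dividing by $\Lambda^{1/2}$ finishes the proof. ∎

*Proof of Theorem 3.* The limit superior is finite by Proposition 3.1.

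For each large $k$, choose $N$ satisfying (1.2), and put $D=n^k$. Order the eigenvalues $z_i(\zeta)$ of $T_{b_*+\zeta b}$ by decreasing modulus, and define
$$u_k(\zeta):=\frac1D\sum_{i\le D}\log|z_i(\zeta)| .$$
Then $Du_k$ is the logarithm of the spectral radius of the $D$-th exterior power of $T_{b_*+\zeta b}$. The logarithm of the spectral radius of a holomorphic matrix function is subharmonic [Ve]. So $u_k$ is subharmonic on $\mathbb C$.

Fix $S>0$. For $|\zeta|\le3S$, we have $\log|z_i(\zeta)|\le C_S$, with $C_S\ge0$ independent of $k$. By Theorem 2, $u_k(0)$ is bounded below. The Riesz representation of $u_k$ then gives
$$\sup_k\int_{-S}^S|u_k(\zeta)|\,d\zeta<\infty .$$

By Fatou's lemma, for almost every $\zeta\in[-S,S]$ there is $C(\zeta)$ such that $u_k(\zeta)\ge-C(\zeta)$ for infinitely many $k$. For these $k$, at least $D/2$ eigenvalues have modulus at least $e^{-2C(\zeta)-C_S-1}$. Since $D\asymp N^\delta$, the theorem follows. ∎

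## 4. Proof of the key estimate

### 4.1. Reduction to a single cluster

The constants in this subsection depend only on $m$ and on bounds for finitely many $\eta$-derivatives of $\beta(X,n\eta)$. For the cutoff $b_*$, they are independent of $n$.

**The sampling operator.** Define
$$Rf:=\big(f^{(\ell)}(y_v)\big)_{v\in\mathcal A^k,\ \ell<m}.$$
It is uniformly bounded, by the Sobolev inequality.

To construct $J$, take $\phi\in C_c^\infty((-\frac12,\frac12))$ equal to 1 near 0. Put $a_0=\min(a,1)$ and
$$Jc(y):=\sum_{v,\ell}c_{v,\ell}\,\phi\Big(\frac{y-y_v}{a_0}\Big)\frac{(y-y_v)^\ell}{\ell!}.$$
The nodes are $a$-separated. Hence $RJ=I$, and $\|J\|$ is bounded in terms of $m$ and $a_0$.

**The cutoff.** For large $N$, the kernel (2.3) and its first $m+1$ derivatives in $y$ are $\mathcal O(\langle y-y'\rangle^{-m-3})$. Indeed, derivatives in the first argument of $\kappa$ carry a factor $L^{-1}=o(1)$. Schur's test gives, for each $u\in\mathcal A^{k-1}$,
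$$\sum_{j'\in\mathcal A}|Bg|_{uj'}^2\le C\int|g(y_u+s)|^2w(s)\,ds,\qquad
w(s):=\sum_{j'\in\mathcal A}\langle s-aj'\rangle^{-2m-2}. \tag{4.1}$$

**Taylor expansion.** By (2.4), there are unimodular $\omega_{j,u}$ such that
$$Gf(y_u+s)=\sum_{j\in\mathcal A}\omega_{j,u}e^{ijs/n}f(y_{ju}+s/\Lambda)=P_u(s)+E_u(s).$$
Here $P_u$ is obtained by replacing $f$, in the $j$-th term, with its Taylor polynomial of degree $m-1$ at $y_{ju}$. The remainder is
$$E_u(s)=\sum_j\omega_{j,u}e^{ijs/n}r_j(s).$$
Taylor's formula and the Sobolev inequality give
$$|r_j(s)|\le C(|s|/\Lambda)^m|f|_{ju},\qquad |r_j'(s)|\le C\Lambda^{-1}|f|_{ju}\qquad\text{for }|s|\le\Lambda . \tag{4.2}$$
The substitution $s=\Lambda s'$ gives
$$\int_{|s|\ge\Lambda}|r_j(s)|^2|s|^{-2m-2}ds\le C\Lambda^{-2m-1}|f|_{ju}^2 . \tag{4.3}$$

**Freezing the symbol.** Put $X_u:=y_u/L\in\mathcal C$. Let $B_u$ be the Fourier multiplier with symbol $\beta(X_u,n\eta)$.

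In the variable $s=y-y_u$, the kernels of $B$ and $B_u$ differ by
$$\mathcal O\big(L^{-1}(1+|s|+|s'|)\langle s-s'\rangle^{-\infty}\big),$$
and so do their derivatives. Consequently, the jets of $BP_u$ and $B_uP_u$ at the points $s=aj'$ differ by $o(1)$ times the size of the coefficients of $P_u$. This is uniform in $u$.

**The three estimates needed.** We will take $\Delta$ diagonal. Let $c_u$ be the part of $\Delta Rf$ indexed by the words $ju$, $j\in\mathcal A$. Suppose that, for every $u$:

- **(a)** $\int|E_u|^2w\,ds\le\varepsilon_1^2\sum_j|f|_{ju}^2$;
- **(b)** $\int|P_u|^2w\,ds\le C\|c_u\|^2$;
- **(c)** the jets of order less than $m$ of $B_uP_u$ at the points $aj'$ form the vector $V_uc_u$, where $\|V_u^{\pm1}\|\le C$.

Both families of blocks, $\{ju\}_j$ and $\{uj'\}_{j'}$, partition $\mathcal A^k$. So the matrices $V_u$ combine into an invertible matrix $V$ with the same bounds. Applying (4.1) and summing over $u$ gives (3.1) and (3.2), with
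$$\varepsilon=C\varepsilon_1+o(1).$$

### 4.2. Proof of part 1 of Proposition 3.3

Here constants may depend on $n$, $m$ and $\beta$, but not on $t$. Let $K\ge2n$ be a constant, fixed below, and assume $\Lambda\ge2nK$. Choose $k$ so that
$$a\in[1/K,\ \Lambda/K).$$
Put $a':=\max(a,1)$. Let $\Delta$ multiply the derivatives of order $\ell$ by $(a'/\Lambda)^\ell$, so that we may take
$$\sigma=(a'/\Lambda)^{m-1}.$$

1\. We have $\int|s|^{2m}w\,ds\le C(a')^{2m}$. Since $na\le\Lambda/2$, we also have $w(s)\le C|s|^{-2m-2}$ for $|s|\ge\Lambda$. Thus (4.2) and (4.3) give (a), with
$$\varepsilon_1=C(a'/\Lambda)^m .$$

2\. With our choice of $\Delta$,
$$P_u(s)=\sum_{j\in\mathcal A}\sum_{\ell<m}\omega_{j,u}\,(c_u)_{j,\ell}\,e^{ijs/n}\frac{(s/a')^\ell}{\ell!}.$$
This implies (b).

3\. For a polynomial $P$,
$$B_u(e^{i\eta s}P)=e^{i\eta s}\sum_{\ell\ge0}\frac1{\ell!}\,\partial_\eta^\ell\big[\beta(X_u,n\eta)\big]\,(-i\partial_s)^\ell P .$$
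At $\eta=j/n$, in the basis $(s/a')^\ell/\ell!$, this is a triangular matrix with bounded entries. Its diagonal entries equal $\beta(X_u,j)$. They are bounded away from zero for large $t$, because $X_u$ is then close to $\mathcal A$.

It follows that $V_u$ is the product of the matrix $H_m(a)$ of Appendix A and a matrix which is bounded with bounded inverse. So (c) holds whenever $H_m(a)^{\pm1}$ is bounded. In that case
$$\varepsilon/\sigma\le Ca'/\Lambda+o(1). \tag{4.4}$$

4\. We now fix the parameters.

If $a\ge K$, take $m=n$. By part 1 of Lemma A.1, the constants $C_0$ and $C$ are independent of $K$ and $t$, provided that $K$ is large. The right side of (4.4) is at most $C/K+o(1)$. Fix $K$ so large that this is below $1/(20C_0^4)$.

If $a\in[1/K,K)$, take $m$ from part 2 of Lemma A.1. The constants now depend on $K$, but not on $t$. The right side of (4.4) is at most $CK/\Lambda+o(1)$. This is below $1/(20C_0^4)$ when $t$ is large.

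In both cases $\sigma\ge\Lambda^{1-m}$, and we may increase $\varepsilon$ to $\sigma/(20C_0^4)$. ∎

### 4.3. Proof of part 2 of Proposition 3.3

Now $m=1$ and $\Delta=\sqrt n\,I$. All constants must be independent of $n$, so we use orthogonality in $j$.

Condition (1.2) says that $|a/2\pi-1|\le1/\Lambda$. Put $I_n:=[-4\pi n,4\pi n]$, which is contained in $[-\Lambda,\Lambda]$ when $t/n$ is large. Then
$$w\le C\ \text{ on }\mathbb R,\qquad w(s)\le Cn|s|^{-4}\ \text{ outside }I_n .$$
For all coefficients $\alpha_j$,
$$\int_{I_n}\Big|\sum_j\alpha_je^{ijs/n}\Big|^2ds=8\pi n\sum_j|\alpha_j|^2 . \tag{4.5}$$

1\. Write $r_j(s)=\int_0^sr_j'(s')\,ds'$. Minkowski's inequality, (4.5) and (4.2) give
$$\|E_u\|_{L^2(I_n)}\le\sqrt{8\pi n}\int_{I_n}\Big(\sum_j|r_j'(s')|^2\Big)^{1/2}ds'
\le C\sqrt n\,\frac n\Lambda\Big(\sum_j|f|_{ju}^2\Big)^{1/2}.$$
Outside $I_n$, use $|E_u|^2\le n\sum_j|r_j|^2$. By (4.2) and (4.3),
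$$\int_{\mathbb R\setminus I_n}|E_u|^2w\,ds\le Cn^2\big(n^{-1}\Lambda^{-2}+\Lambda^{-3}\big)\sum_j|f|_{ju}^2 .$$
This proves (a), with $\varepsilon_1=C\sqrt n\cdot n/\Lambda$.

2\. We have $P_u(s)=n^{-1/2}\sum_j\omega_{j,u}(c_u)_je^{ijs/n}$. Then (b) follows from (4.5) on $I_n$, and from the Cauchy–Schwarz inequality outside $I_n$.

3\. The profile of $b_*$ equals 1 at every $(X_u,j)$, so $B_uP_u=P_u$. Therefore
$$V_u=n^{-1/2}\big(e^{iajj'/n}\big)_{j',j}\,\operatorname{diag}(\omega_{j,u}).$$
Put $\gamma:=(a-2\pi)n$, so that $|\gamma|\le2\pi n/\Lambda$. We expand
$$e^{iajj'/n}=\sum_{\ell\ge0}\frac{(i\gamma)^\ell}{\ell!}\Big(\frac{j'}n\Big)^\ell e^{2\pi ijj'/n}\Big(\frac jn\Big)^\ell .$$
The matrix $n^{-1/2}(e^{2\pi ijj'/n})$ is unitary. Hence $V_u$ is within $e^{|\gamma|}-1\le Cn/\Lambda$ of a unitary matrix. This gives (c) and finishes the proof. ∎

## Appendix A. Hermite interpolation by exponential polynomials

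Let $a>0$ and $a'=\max(a,1)$. Denote by $H_m(a)$ the $mn\times mn$ matrix which sends the coefficients of
$$g(s)=\sum_{j\in\mathcal A}\sum_{\ell<m}c_{j,\ell}\,e^{ijs/n}\frac{(s/a')^\ell}{\ell!}$$
to the values $g^{(\ell)}(aj')$, for $j'\in\mathcal A$ and $\ell<m$. Its entries are bounded in terms of $n$ and $m$.

**Lemma A.1.**

1. *There are $K_0$ and $C$, depending only on $n$, such that $\|H_n(a)^{-1}\|\le C$ for all $a\ge K_0$.*
2. *For every $K>1$ there is $m$ such that $H_m(a)^{-1}$ exists and is bounded on $[1/K,K]$.*

*Proof.* 1. Put $P_j(x):=\sum_{\ell<n}c_{j,\ell}x^\ell/\ell!$. For $a\ge1$,
$$g^{(\ell)}(aj')=\sum_{j\in\mathcal A}(ij/n)^\ell e^{iajj'/n}P_j(j')+\mathcal O(\|c\|/a).$$
For fixed $j'$, the main term is a fixed Vandermonde matrix applied to the vector $(e^{iajj'/n}P_j(j'))_j$. So it determines all the numbers $P_j(j')$, with bounds independent of $a$. Each $P_j$ has degree less than $n$, so these values determine $c$, again with uniform bounds. The error term is absorbed for large $a$.

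2. Put $d=mn$. Let $S,S'$ be Hermitian $d\times d$ matrices with simple eigenvalues $s_\alpha,\eta_\alpha$. The Harish-Chandra–Itzykson–Zuber formula [IZ] states that
$$\frac{\det(e^{is_\alpha\eta_{\alpha'}})}{\prod_{\alpha<\alpha'}(s_{\alpha'}-s_\alpha)(\eta_{\alpha'}-\eta_\alpha)}
=c_d\int_{\mathrm U(d)}e^{i\operatorname{tr}(SUS'U^*)}\,dU,\qquad c_d\ne0 .$$

Let $S_m$ have the eigenvalues $0,\dots,n-1$, each with multiplicity $m$. Let $S\to aS_m$ and $S'\to S_m/n$. By taking divided differences, we see that the left side tends to a nonzero multiple of
$$\det\Big(\partial_s^\ell\partial_\eta^{\ell'}e^{is\eta}\big|_{s=aj',\ \eta=j/n}\Big)_{(j',\ell),\,(j,\ell')} .$$
This is a nonzero multiple of $\det H_m(a)$. Thus $H_m(a)$ is invertible if and only if
$$\mathbb E\,e^{iaZ_m}\ne0,\qquad Z_m:=n^{-1}\operatorname{tr}(S_mUS_mU^*),$$
where $U$ is Haar distributed.

We use the following case of the theorem of Mingo–Śniady–Speicher [MSS] on second order freeness. If deterministic Hermitian matrices $S_m$ are uniformly bounded and have a limiting eigenvalue distribution, then the centered trace $\operatorname{tr}(S_mUS_mU^*)-\mathbb E\operatorname{tr}(S_mUS_mU^*)$ converges in distribution to a Gaussian.

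Our matrices have a fixed eigenvalue distribution. Hence, for some $\nu\ge0$,
$$|\mathbb E\,e^{iaZ_m}|\to e^{-\nu a^2/2}\quad\text{as }m\to\infty,$$
locally uniformly in $a$. For large $m$, the determinant therefore has no zero on $[1/K,K]$. The inverse is bounded there by continuity. ∎

**Remark.** For two branches, the central limit theorem is not needed. Direct computation gives
$$|\det H_2(a)|=(a')^{-2}\big((a/2)^2-4\sin^2(a/4)\big)>0 .$$
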